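\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}

\begin{document}

\title{W*-superrigidity of graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
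For a finite graph $\Gamma$, let $B_n\Gamma$ be the fundamental group of the space of $n$ unlabeled points on $\Gamma$.

We prove that, for each $n\ge 2$ and almost every $\Gamma$, the group $B_n\Gamma$ is W*-superrigid: no other countable group has the same von Neumann algebra. The same holds for pure graph braid groups. The graphs in question form an explicit class, which contains all large complete graphs. Within this class the von Neumann algebra determines both $n$ and $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{braid group} $B_n\Gamma$ of a graph $\Gamma$ is the fundamental group of the space of $n$ distinct unlabeled points, or \emph{strands}, on $\Gamma$. Labeling the strands gives the \emph{pure braid group} $P_n\Gamma$.

These groups have always been studied by comparison with right-angled Artin groups. Abrams \cite{Ab} showed that they act geometrically on CAT(0) cube complexes, and Crisp and Wiest \cite{CW} embedded them in right-angled Artin groups. Farley and Sabalka \cite{FS} computed presentations for all of them, and conjectured that $B_2\Gamma$ has commutator relators when $\Gamma$ is planar. Ko and Park \cite{KP} proved this. Two questions lie behind much of this work. How far is a graph braid group from being a right-angled Artin group, and how much of the graph does it remember? For the first, see \cite{KKP}, and \cite{AO} for its large-scale version. For the second, Sabalka \cite{Sa} recovered a tree from its braid group on four or five strands.

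We consider both questions for the von Neumann algebra $LG$ of a group $G$, the weak closure of the span of the left translations $u_g$ on $\ell^2G$. This algebra can forget a great deal. The group $G$ is \emph{W*-superrigid} if $LG\cong L\Lambda$ implies $G\cong\Lambda$ for every countable group $\Lambda$. Ioana, Popa and Vaes \cite{IPV} found the first examples among generalized wreath products. Later examples include wreath-like products \cite{CIOS} and certain graph products of these \cite{CDD}. A recent preprint \cite{MCG} treats mapping class groups and central quotients of the classical braid groups. No nontrivial right-angled Artin group is W*-superrigid, although Horbez and Ioana \cite{HI} have distinguished many of their algebras from each other.

Call a finite simple graph \emph{$k$-rich} if its vertices can be split into two sets $V_1,V_2$ so that any $k$ or fewer vertices have a common neighbor in $V_1$ and another in $V_2$. For fixed $k$, almost all graphs are $k$-rich, and so are all large complete graphs.

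\begin{theorem}\label{thm:main}
Let $n\ge2$, let $\Gamma$ be $13n$-rich, and let $G$ be $B_n\Gamma$ or $P_n\Gamma$. Then $G$ is W*-superrigid. More precisely, suppose that $LG=L\Lambda$ for a countable group $\Lambda$ with canonical unitaries $v_h$. Then there are an isomorphism $\delta:G\to\Lambda$, a character $\chi:G\to\mathbb{T}$ and a unitary $w$ such that $wu_gw^*=\chi(g)v_{\delta(g)}$ for all $g\in G$.
\end{theorem}

\begin{theorem}\label{thm:graph}
Let $n,n'\ge2$, let $\Gamma$ be $13n$-rich, and let $\Gamma'$ be $13n'$-rich. Then $L(B_n\Gamma)\cong L(B_{n'}\Gamma')$ if and only if $n=n'$ and $\Gamma\cong\Gamma'$. The same holds for pure braid groups.
\end{theorem}

In particular, Theorem \ref{thm:graph} solves the isomorphism problem among these groups, including the case of two strands.

As in \cite{IPV}, we analyze the comultiplication $\Delta(v_h)=v_h\otimes v_h$. We follow the images of certain free subgroups of $G$, called blocks, in which one strand runs around a subgraph. Popa's spectral gap method and a count of strands show that $\Delta$ sends blocks into blocks. Ioana's ultrapower technique then shows that it keeps different blocks apart. This yields a permutation matrix with operator entries, indexed by the vertices of $\Gamma$. We prove that the entries are scalars, and recover the group elements by intersecting modules attached to blocks. Comparing the conjugating unitaries of overlapping subgroups is an idea familiar from graph products \cite{CDD,HI}.

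Section \ref{sec:back} collects the analytic tools, and Section \ref{sec:blocks} the geometric ones. Section \ref{sec:locate} locates commuting subalgebras, for an arbitrary graph. The two theorems are proved in Section \ref{sec:main}, and Section \ref{sec:ex} gives examples.

\section{Background on Group von Neumann Algebras}\label{sec:back}

\subsection{A motivating example}

\begin{example}\label{ex:theta}
Since $L\mathbb{Z}\cong L\mathbb{Z}^2$, one may replace a vertex group of a right-angled Artin group by $\mathbb{Z}^2$ without changing the von Neumann algebra. So commutation relations alone cannot single out the group elements.

Cycles in a graph satisfy further relations. The three cycles of a theta graph represent $a$, $b$ and $ab$ in the free group $\langle a,b\rangle$. Suppose that an automorphism of $L\langle a,b\rangle$ preserves $L\langle a\rangle$, $L\langle b\rangle$ and $L\langle ab\rangle$. If it sends $u_a$ to $\sum\alpha_iu_a^i$ and $u_b$ to $\sum\beta_ju_b^j$, then $a^ib^j\in\langle ab\rangle$ whenever $\alpha_i\beta_j\ne0$. Hence it multiplies $u_a$ and $u_b$ by scalars. This is the source of rigidity. The work lies in finding such subalgebras, which at first are visible only in pieces and up to conjugacy.
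\end{example}

\subsection{Intertwining}

Let $G$ be a countable group and $Q$ a finite factor with separable predual. Put $\cM=LG\ovt Q$, and $\cM_F=LF\ovt Q$ for $F\le G$. Normalized traces are written $\tau$. Each $b\in\cM$ has a Fourier series $\sum u_g\otimes b_g$, and $\Pi_S(b)$ denotes the part with $g\in S$.

A \emph{unitary group} is a subgroup $\cG$ of $U(p\cM p)$, where the projection $p$ is $1$ unless we have cut down by it. We write $\cG'$ for the commutant in $p\cM p$, and $\cG''$ for the von Neumann algebra generated by $\cG$. An \emph{intertwiner} from $\cG$ to a subalgebra $\cN$ is a finite row $v$ over $p\cM$ with $uv=v\psi(u)$ for $u\in\cG$, where $\psi$ is a normal $*$-homomorphism from $\cG''$ to matrices over $\cN$.

Let $\cE(\cG,\cN)\subset L^2\cM$ be the closed span of the entries of all intertwiners. It is the range of the join of the projections of finite trace in $p\langle\cM,e_\cN\rangle p$ that commute with $\cG$. It is stable under left multiplication by $\cG$ and $\cG'$, and under right multiplication by the normalizer of $\cN$. Following Popa \cite{Po}, we write $\cG''\prec\cN$ if it is nonzero. We abbreviate $\cE(\cG,\cM_F)$ to $\cE(\cG,F)$.

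Let $\cF$ be a countable family of subgroups. A subset of $G$ is \emph{small} if it lies in a finite union of sets $gFh$ with $F\in\cF$. A bounded set $\mathcal{V}\subset\cM$ is \emph{concentrated on $\cF$} if $\sup_{b\in\mathcal{V}}\|b-\Pi_S(b)\|_2$ can be made arbitrarily close to $0$ with $S$ small. A bounded sequence \emph{escapes $\cF$} if $\|\Pi_S(b_k)\|_2\to0$ for all small $S$. Both properties survive multiplication by fixed elements on either side.

\begin{lemma}[{\cite[Section 2]{Va13}}]\label{lem:kappa}
There is a unique projection $\kappa=\kappa_\cF(\cG)\in\cG'$ such that $\cG\kappa$ is concentrated on $\cF$ and some sequence in $\cG(p-\kappa)$ escapes $\cF$. The unit ball of $\cG''\kappa$ is concentrated on $\cF$. The projection $\kappa$ is the join of the left supports of the spaces $\cE(\cG,F)$, $F\in\cF$. It commutes with the normalizer of $\cG''$, and so is central in $\cG'$. Moreover
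$$\kappa_F(\cG)\,\kappa_{F'}(\cG)=\kappa_{\{F\cap gF'g^{-1}\,:\,g\in G\}}(\cG).$$
\end{lemma}

It follows that $\kappa$ can only increase when $\cG$ is replaced by a subgroup, and is unchanged if the subgroup has finite index. Uniqueness also gives a \emph{restriction principle}: if $\cG\subset\cM_C$, then $\kappa_\cF(\cG)$ lies in $\cM_C$, and can be computed there using the family of all $C\cap gFg^{-1}$.

The next lemma is a version of Popa's standard mixing argument.

\begin{lemma}\label{lem:conj}
\emph{(Conjugators)} Let $F\le C\le N_G(F)$. Assume that $\kappa_{F\cap gFg^{-1}}(\cG)=0$ for all $g\notin C$.
\begin{enumerate}
\item If $\xi,\eta\in\cE(\cG,F)$ are bounded, then $\xi^*\eta\in\cM_C$. The unit ball of $(\cG\cup\cG')''\kappa_F(\cG)$ is concentrated on $C$.
\item If $C$ is infinite and icc, there is a partial isometry $w$ with $ww^*=\kappa_F(\cG)$, $\cE(\cG,F)=wL^2\cM_C$ and $w^*(\cG\cup\cG')w\subset\cM_C$.
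\end{enumerate}
\end{lemma}

We call $w$ a \emph{conjugator} for $(\cG,F)$.

\begin{proof}
Let $(v,\psi)$ and $(v',\psi')$ be intertwiners. We may assume that $\psi(1)$ is the support of $\Pi_F(v^*v)$. Choose $u_k\in\cG$ escaping all $F\cap gFg^{-1}$ with $g\notin C$. Since $\psi(u_k)\Pi_F(v^*v)=\Pi_F(v^*u_kv)$, the sequence $\psi(u_k)$ escapes them too.

The matrix $b=v^*v'-\Pi_C(v^*v')$ satisfies $b=\psi(u_k)b\psi'(u_k)^*$. For $g,g'\notin C$, the set $F\cap g'Fg^{-1}$ is empty or a coset of $F\cap gFg^{-1}$, so $\Pi_F(u_{g'}^*\psi(u_k)u_g)\to0$. Approximating $b$ by finite Fourier sums gives $\|b\|_2^2=\langle\psi(u_k)b\psi'(u_k)^*,b\rangle\to0$. Thus $\xi^*\eta\in\cM_C$.

The bounded elements of $\cE(\cG,F)$ now form a right $\cM_C$-module closed under polar decomposition. A maximal family of partial isometries $w_j$ in it with orthogonal ranges gives $\cE(\cG,F)=\bigoplus w_jL^2\cM_C$ and $\sum w_jw_j^*=\kappa_F(\cG)$. For $x\in(\cG\cup\cG')''$ we have $w_j^*xw_l\in\cM_C$, which proves (1). In (2), $\cM_C$ is a II$_1$ factor. So we may make the projections $w_j^*w_j$ orthogonal and put $w=\sum w_j$.
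\end{proof}

\subsection{Relative amenability}

For a countable $G$-set $X$, put $\cB_X=(\ell^\infty X\rtimes G)\ovt Q\supset\cM$. When $X=G/C$ this is the basic construction for $\cM_C\subset\cM$. Let $y_X(\cG)$ be the largest projection $z\in\cG'$ such that $\tau(\,\cdot\,z)$ extends to a $\cG$-central positive functional on $\cB_X$. This is relative amenability in the sense of \cite{OP}. We use the following standard properties; see also \cite[Section 2.2]{Io15}.
\begin{itemize}
\item The projection $y_X(\cG)$ is central in $\cG'$ and depends only on $\cG''$. It is nonzero if some nonzero $\cG$-central positive functional on $\cB_X$ is normal on $\cM$.
\item We have $\kappa_C\le y_{G/C}$ and $y_{X\sqcup Y}=y_X\vee y_Y$. If there is a $G$-map $X\to Y$, then $y_X\le y_Y$.
\item If $X$ has amenable stabilizers, then $y_X=y_G$, where $G$ acts on itself by translation.
\end{itemize}
Call $\cG$ \emph{nowhere amenable} if $y_G(\cG)=0$. Such a group has $\kappa_C(\cG)=0$ for every amenable $C$. The next argument follows \cite[Proposition 2.7]{PV14}.

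\begin{lemma}\label{lem:prod}
$y_X(\cG)\,y_Y(\cG)=y_{X\times Y}(\cG)$.
\end{lemma}

\begin{proof}
Let $z$ be the left side; only $z\le y_{X\times Y}$ needs proof. Day's convexity argument and the Powers--St{\o}rmer inequality give almost $\cG$-central vectors $\xi_k\in L^2\cB_X=\ell^2X\otimes L^2\cM$ whose left and right vector functionals on $\cM$ tend in norm to $\tau(\,\cdot\,z)$. Cutting by spectral projections of their densities, we may assume that these functionals are at most $2\tau$. Choose $\eta_k\in L^2\cB_Y$ likewise. The vectors $\xi_k\otimes\eta_k$ in $L^2\cB_X\otimes_\cM L^2\cB_Y=L^2\cB_{X\times Y}$ satisfy
$$\|[u,\xi_k\otimes\eta_k]\|\le\sqrt2\,(\|[u,\xi_k]\|+\|[u,\eta_k]\|),$$
and their left functionals on $\cM$ tend to $\tau(\,\cdot\,z)$. Take a limit of their vector functionals on $\cB_{X\times Y}$.
\end{proof}

\subsection{Deformations and the comultiplication}

\begin{theorem}[{\cite{IPP}; see also \cite[Theorem 5.4]{PV10} and \cite[Section 2]{Io15}}]\label{thm:ipp}
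Let $\cN=\cN_1*_{\cN_0}\cN_2$ be a tracial amalgamated free product. There are a tracial algebra $\widetilde\cN\supset\cN$ and trace-preserving automorphisms $\alpha_t$ of $\widetilde\cN$, tending pointwise to the identity as $t\to0$, with two properties.
\begin{enumerate}
\item The $\cN$-bimodule $L^2\widetilde\cN\ominus L^2\cN$ has the form $L^2\cN\otimes_{\cN_0}\mathcal{H}$.
\item If $\cC\subset z\cN z$ is a subalgebra with $\cC\not\prec\cN_1$ and $\cC\not\prec\cN_2$, then $\inf_{c\in U(\cC)}\|E_\cN(\alpha_t(c))\|_2=0$ for $0<t<1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:delta}
Let $M=L\Lambda$ be a II$_1$ factor, and define $\Delta:M\to M\ovt M$ by $\Delta(v_h)=v_h\otimes v_h$. Let $M_1,M_2\subset M$ be subalgebras.
\begin{enumerate}
\item \cite[Proposition 7.2]{IPV} If $M_1$ has no amenable direct summand, then $\Delta(M_1)z$ is nonamenable relative to $1\otimes M$ for every nonzero projection $z$ commuting with $\Delta(M_1)$.
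\item \cite{Io12}, \cite[Theorem 4.1]{DHI} If $\Delta(M_1)\prec M_2\ovt M$, there are subgroups $\Sigma_1\ge\Sigma_2\ge\cdots$ of $\Lambda$ with $M_1\prec L\Sigma_k$ for all $k$ and $M_2'\cap M\prec L(\bigcup_kC_\Lambda(\Sigma_k))$.
\item \cite[Theorem 3.1]{IPV} If $M=LG$ and $\inf_{g\in G}\max_{h\in\Lambda}|\tau(u_gv_h^*)|>0$, then there are $\delta,\chi,w$ as in Theorem \ref{thm:main}.
\end{enumerate}
\end{theorem}

\section{Blocks in Graph Braid Groups}\label{sec:blocks}

\subsection{The discretized configuration space}

From now on $n\ge2$, and graphs are finite, simple and connected, with a vertex of degree at least three. Let $V$ be the vertex set of $\Gamma$, and $\Gamma_W$ the subgraph induced on $W\subset V$. We write $P=P_n\Gamma$, and $G$ denotes $B_n\Gamma$ or $P$.

Cut each edge into $n+2$ \emph{segments}; the words vertex and edge still refer to the original graph. Let $D$ be the union of the product cells in $\Gamma^n$ whose factors have disjoint closures. This nonpositively curved cube complex is a deformation retract of the labeled configuration space, which is connected \cite{Ab}. The group $G$ acts freely on the universal cover $\widetilde D$, and is torsion-free.

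A $1$-cell of $D$ has a \emph{label} $(i,e)$, recording that strand $i$ crosses segment $e$. Two labels \emph{commute} if their strands differ and their segments are disjoint. For a set $T$ of labels, $\lk T$ is the set of labels commuting with all of $T$. Let $\bA$ be the right-angled Artin group on the labels, and $\bA_T$ the subgroup generated by $T$. Moves available at a configuration span a cube exactly when their labels commute. So, as in \cite{CW}, $P\le\bA$ and $\widetilde D$ is convex in the universal cover of the Salvetti complex.

For a $0$-cell $x$ of $\widetilde D$, the \emph{parabolic subgroup} $P_T(x)=P\cap x\bA_Tx^{-1}$ consists of the loops at $x$ with labels in $T$. Suppose that $T$ involves only strand $i$. Then $P_T(x)$ is trivial, or it is the free group $\pi_1\Theta$ of loops of strand $i$ in a connected subgraph $\Theta\subset\Gamma$ without leaves, the other strands being parked off $\Theta$. We call it a \emph{one-strand subgroup}.

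\begin{lemma}\label{lem:para}
\begin{enumerate}
\item For $a\in\bA$ we have $P_T(x)\cap a\bA_{T'}a^{-1}=P_{T''}(x')$. Here $x'$ is joined to $x$ by a path in $\widetilde D$ with labels in $T$, and $T''$ consists of the labels in $T\cap T'$ that commute with all labels on a shortest path from $x'$ to $a\bA_{T'}$.
\item For each label $t$ we have $P_{\{t\}\cup\lk t}(x)=P_{\lk t}(x)$.
\item If $F=\pi_1\Theta$ is a one-strand subgroup, then $N_G(F)=F\times Z$, where $Z$ is the group of motions in $G$ of the other strands in $\Gamma-\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a closest pair $x',x''$ in the convex subcomplexes spanned by $\widetilde D\cap x\bA_T$ and $a\bA_{T'}$. An element $g$ of the intersection carries it to another closest pair. The bridge between two convex subcomplexes of a CAT(0) cube complex is a product. Hence the labels from $x'$ to $gx'$ lie in $T''$. Conversely, $x'\bA_{T''}x'^{-1}=x''\bA_{T''}x''^{-1}$.

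(2) Moves with labels in $\lk t$ do not affect whether $t$ is available. So allowing $t$ either changes nothing or multiplies the relevant subcomplex by an interval.

(3) Write $F=P_T(x)$, where $T$ is the set of labels of strand $i$ on $\Theta$. Some cyclically reduced loop uses all of $T$. Hence $x\bA_Tx^{-1}$ is the smallest parabolic subgroup of $\bA$ containing $F$, and its normalizer is $x\bA_{T\cup\lk T}x^{-1}$ \cite[Section 3]{AM}. So if $g$ normalizes $F$, then $g$ fixes strand $i$, and $gx$ is joined to $x$ by a path with labels in $T\cup\lk T$. The subcomplex of $D$ swept out by such paths is the product of $\Theta$ with a configuration space of the other strands.
\end{proof}

By (1), parabolic subgroups of a one-strand subgroup are free factors of it.

\subsection{Blocks and regions}

\begin{definition}
A set $W\subset V$ is \emph{admissible} if $\Gamma_W$ is connected, has no leaves, and has nonabelian fundamental group. If exactly one strand of $x$ lies on $\Gamma_W$, let $F_W(x)$ be the group of loops of that strand in $\Gamma_W$. A \emph{region} at $x$ is a product
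$$F_{W_1}(x)\times\cdots\times F_{W_n}(x)$$
with $W_1,\dots,W_n$ disjoint and admissible. A \emph{block} is a factor $F=F_W(x)$ of a region, and we put $V(F)=W$.
\end{definition}

Admissible sets have at least four vertices. Therefore every block satisfies
$$4\le|V(F)|\le r,\qquad\text{where } r=r(\Gamma)=|V|-4(n-1).$$
There are finitely many conjugacy classes of blocks.

\begin{lemma}\label{lem:blocks}
Let $F$ be a block and $R$ a region.
\begin{enumerate}
\item The intersection of two blocks is cyclic or a block. The blocks contained in $F$ are the $F$-conjugates of the groups $\pi_1\Gamma_W$ with $W\subset V(F)$ admissible. They are malnormal in $F$.
\item The groups $G$ and $N_G(F)$ are icc.
\item If $F_0\le F$ is a block and $g\in G$, then $N_G(F)\cap gF_0g^{-1}$ is $F$-conjugate into $F_0$. If $R_0\le R$ is a region, then $R\cap gR_0g^{-1}$ is $R$-conjugate into $R_0$.
\item The region $R$ is the intersection of the normalizers of its factors. A block with the same vertex set as a factor of $R$ meets $R$ inside that factor.
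\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:para}(1) to blocks $F$ and $F'$. The shortest path in that statement lies in $\widetilde D$, by convexity. The intersection is trivial unless both blocks have the same strand and the path does not move it. The other strands start off $\Gamma_{V(F)}$, and can enter an edge of this graph only through one of its ends. So the edges all of whose labels lie in $T''$ are those of $\Gamma_W$, where $W$ is the set of vertices in $V(F)\cap V(F')$ that the path does not visit. Passing to a component and pruning leaves gives another induced subgraph. This proves (1), since free factors are malnormal.

Roots in $\bA$ are unique, so a subgroup of $P$ with trivial center is icc. By Lemma \ref{lem:para}(3), an element centralizing a block has no label of the strand of that block in its cyclically reduced form. So regions have trivial centralizer in $P$, and $P$ and $N_P(F)$ are icc. A torsion-free group with an icc subgroup of finite index is icc, and (2) follows. Statements (3) and (4) follow from Lemma \ref{lem:para} by comparing labels.
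\end{proof}

\subsection{Rich graphs}

In this subsection $\Gamma$ is $13n$-rich. Choosing common neighbors one at a time, we see that if $|S|+j\le13n+1$, then each of $V_1,V_2$ contains a $j$-clique that is disjoint from $S$ and joined to all of $S$.

Say that a block $H$ is \emph{separated from} a block $H'$ if some block $H''\ge H$ satisfies $|V(H'')\cup V(H')|>r$.

\begin{lemma}\label{lem:chain}
Let $H=F_A(x)$, with $A$ admissible and $|A|\le14$.
\begin{enumerate}
\item $H$ is a block, and it is separated from each block $H'$ with $V(H')\not\subset A$.
\item There are blocks $H=H_0<H_1<\cdots<H_{r-|A|}$, each separated from the next.
\end{enumerate}
\end{lemma}

\begin{proof}
By richness, $\Gamma_{V-A}$ is connected, and the complement of any $4(n-1)$ vertices is admissible. For (1), take $a\notin A$ and a $4(n-1)$-clique $K$ that contains $a$ and misses $A$. Divide $K$ into $4$-cliques, and move one of the other strands onto each. This gives a block containing $H$ with vertex set $V-K$, which has $r$ elements and omits $a$.

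For (2), choose a $4(n-1)$-clique $K\subset V_2-A$ and move the other strands onto it. We order $V-A$ as $a_1,a_2,\dots$, ending with $K$, so that each $a_j\notin K$ has two neighbors in $A\cup\{a_1,\dots,a_{j-1}\}$ and is joined to a triangle of later vertices.

The set $V_1-A$ comes first. For each of its vertices $c$, list two common neighbors of $A\cup\{c\}$ in $V_1$ and then $c$, omitting repetitions. The set $V_2-A$ is listed backwards, starting from $K$. For each remaining vertex $c$ in it, list a triangle in $V_2$ joined to $A\cup K\cup\{c\}$ and then $c$. Every vertex has two neighbors in $V_1$ and is joined to a triangle in $V_2-A$, so both requirements hold.

Let $H_j$ be the block on $A\cup\{a_1,\dots,a_j\}$. The vertices $a_j,a_{j+1},\dots$ span a connected graph. It contains a $4$-clique through $a_j$ and $n-2$ further $4$-cliques in $K$, all disjoint. As in (1), we get a block containing $H_{j-1}$ that has $r$ vertices and omits $a_j$.
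\end{proof}

A $0$-cell of $\widetilde D$ is \emph{good} if all strands are at vertices of $\Gamma$. A \emph{simple move} carries one strand from a vertex, along an empty edge, to an unoccupied vertex.

\begin{lemma}\label{lem:moves}
Any two good $0$-cells of $\widetilde D$ are joined by simple moves.
\end{lemma}

\begin{proof}
A \emph{state} is a point of the universal cover of the configuration space, up to sliding strands inside open edges. Its \emph{level} is the number of strands in open edges. A \emph{step} moves a strand from an open edge to an unoccupied end. Let $Y_l$ be the graph of states of level at most $l$, joined by steps and simple moves. The graph $Y_n$ is connected. We show that if $Y_l$ is connected and $l\ge1$, then so is $Y_{l-1}$.

Fix a state of level $l$. An \emph{exit} at an end $u$ of an occupied edge is a step to $u$, preceded, if $u$ is occupied, by a simple move from $u$ to a vertex $u^+$. Its \emph{track} is $\{u\}$ or $\{u,u^+\}$. Two exits with disjoint tracks end in the same component of $Y_{l-1}$. Indeed, if their steps move different strands, they commute. Otherwise their results differ by at most three simple moves.

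There are three unoccupied vertices joined to all ends of occupied edges. Call an exit \emph{remote} if $u^+$ is absent or is one of these three. Every track is disjoint from that of a remote exit at the other end of the same edge. Any two remote exits are linked by a sequence of remote exits with consecutive tracks disjoint. So all exits from the state end in one component of $Y_{l-1}$.

This assigns a component of $Y_{l-1}$ to each state of $Y_l$. It is unchanged by a step, since a step is an exit. A simple move at level $l$ along an edge $ab$ commutes with a remote exit whose track misses $a$ and $b$; one exists because $\Gamma$ is simple. So the assignment is constant.
\end{proof}

\section{Locating Commuting Subalgebras}\label{sec:locate}

In this section $\Gamma$ need not be rich, and $\cM=LG\ovt Q$.

\subsection{Hull projections}

Let $\cG$ be nowhere amenable. Write $\kappa(\cG)$ for the projection attached to the family of all blocks, and call $\cG$ \emph{tame} if $\kappa(\cG)=1$. For a block $F$, define the \emph{hull projection}
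$$s_F(\cG)=\kappa_F(\cG)-\kappa_{\{\text{blocks properly contained in }F\}}(\cG).$$
By Lemmas \ref{lem:kappa} and \ref{lem:blocks}(1), nonconjugate blocks give orthogonal hull projections, and their sum is $\kappa(\cG)$. Lemma \ref{lem:conj} applies to $\cG s_F(\cG)$ with $C=N_G(F)$. For $W\subset V$ and $v\in V$, put
$$s_W(\cG)=\sum_{V(F)=W}s_F(\cG),\qquad z_v(\cG)=\sum_{W\ni v}s_W(\cG),$$
where the first sum is over conjugacy classes. If $\cG_0\le\cG$ are nowhere amenable, their hull projections commute, and $s_{F_0}(\cG_0)s_F(\cG)=0$ unless $F_0$ is conjugate into $F$.

To use labels we pass to the pure group. Let $d=[G:P]$. A choice of coset representatives gives an embedding $\iota:\cM\to LP\ovt M_d(Q)$, which is the identity if $G=P$. It preserves concentration and escape for $G$-invariant families of subgroups of $P$. Hence it respects $\kappa$, $s_W$ and $z_v$. It also preserves nowhere amenability, because $B(\ell^2G)\ovt Q=B(\ell^2P)\ovt M_d(Q)$.

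\subsection{Spectral gap}

Let $G=P$. We say \emph{concentrated on $T$} for the family of all $P_T(x)$. By Lemma \ref{lem:para}(1), a group concentrated on $T$ and on $T'$ is concentrated on $T\cap T'$.

Retracting onto $\bA_T$ shows that $\bA_T\cap a\bA_{T'}a^{-1}$ is conjugate into $\bA_{T\cap T'}$. So Lemma \ref{lem:prod} gives $y_{\bA/\bA_T}\,y_{\bA/\bA_{T'}}=y_{\bA/\bA_{T\cap T'}}$. Hence there is a partition of unity $(a_T(\cG))_T$ in the center of $\cG'$ with
$$y_{\bA/\bA_T}(\cG)=\sum_{T'\subset T}a_{T'}(\cG).$$
If $\cG$ is nowhere amenable, then $a_\emptyset(\cG)=0$.

\begin{lemma}\label{lem:gap}
The unitary group of $\cG'a_T(\cG)$ is concentrated on $\lk T$.
\end{lemma}

\begin{proof}
Fix $t\notin\lk T$, and let $T_t$ be the set of all other labels. It suffices to prove concentration on $T_t$. Let $z\le a_T(\cG)$ be the complement of the concentrated part. It is central in $\cG'$. Suppose that $z\ne0$.

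The splitting $\bA=\bA_{T_t}*_{\bA_{\lk t}}\bA_{\{t\}\cup\lk t}$ makes $\cN=L\bA\ovt Q$ an amalgamated free product. By Lemma \ref{lem:para}(1) and (2), a conjugate of either vertex group meets $P$ inside some $P_{T_t}(x)$. So $\cG'z$ intertwines into neither factor.

Theorem \ref{thm:ipp} gives $\epsilon_k\to0$ and $c_k\in U(\cG'z)$ with $\|E_\cN(\alpha_{\epsilon_k}(c_k))\|_2\to0$. Put $\xi_k=(1-E_\cN)\alpha_{\epsilon_k}(c_k)$. For $u\in\cG$ and $b\in\cN$,
$$\|[u,\xi_k]\|_2\le2\|\alpha_{\epsilon_k}(u)-u\|_2\to0,\qquad\langle b\xi_k,\xi_k\rangle\to\tau(bz).$$
The algebra $\langle\cN,e_{\cN_0}\rangle$ acts on $L^2\cN\otimes_{\cN_0}\mathcal{H}$, commutes with the right action, and contains $\cB_{\bA/\bA_{\lk t}}$. A limit of the vector functionals of the $\xi_k$ shows that $z\le y_{\bA/\bA_{\lk t}}(\cG)$. Hence $T\subset\lk t$, a contradiction.
\end{proof}

\subsection{Counting strands}

Call a parabolic subgroup \emph{wide} if it contains nonamenable parabolic subgroups $P_{T_j}(x_j)$, $1\le j\le n-1$, with $T_j\subset\lk T_l$ for $j\ne l$. Let $X$ be the disjoint union of the sets $P/C$, where $C$ runs over the finitely many conjugacy classes of parabolic subgroups that are not wide. For either choice of $G$, put $y(\cG)=y_X(\iota\cG)$.

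\begin{proposition}\label{prop:locate}
\emph{(Location)}
\begin{enumerate}
\item If $\cC$ contains $n-1$ commuting nowhere amenable groups, then $y(\cC)=0$.
\item If $\cG$ is nowhere amenable and commutes with $\cC$, then $\iota(1-\kappa(\cG))\le y(\cC)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $G=P$.

(1) Call the groups $\cG_j$, and suppose that $y_{P/C}(\cC)\ne0$ for a parabolic subgroup $C$. This projection and all the $a_T(\cG_j)$ commute with each other and with every $\cG_l$. So some product $y_{P/C}(\cC)\prod_ja_{T_j}(\cG_j)$ is nonzero. Lemma \ref{lem:gap} gives $T_j\subset\lk T_l$ for $j\ne l$. By Lemma \ref{lem:prod}, each $P/C\times\bA/\bA_{T_j}$ has a nonamenable stabilizer. Hence $C$ is wide.

(2) We may take $\cC=U(\cG')$. Then $y(\cC)$ and the $a_T(\cC)$ are central in $\cG'$. If the statement fails, there is a nonzero central projection $z\le a_T(\cC)$, for some $T$, which is orthogonal to $\kappa(\cG)$ and $y(\cC)$. Some $P_T(x)$ must be wide, so $T$ involves at least $n-1$ strands. By Lemma \ref{lem:gap}, $\cG z$ is concentrated on $\lk T$. This set involves a single strand $i$, which does not occur in $T$.

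Among the parabolic subgroups $F$ with labels in $\lk T$ and $z\kappa_F(\cG)\ne0$, choose one of least rank. Replace $z$ by $z\kappa_F(\cG)$. The group $F=\pi_1\Theta$ is nonabelian. By minimality, Lemma \ref{lem:conj}(1) applies to $\cG z$, and $\cC z$ is concentrated on $N_P(F)=F\times Z$. Since $T$ omits strand $i$, Lemma \ref{lem:prod} gives $z\le y_{P/Z}(\cC)$. So $Z$ is wide.

Only $n-1$ strands move in $Z$. Therefore each strand $j\ne i$ can reach, within $\Gamma-\Theta$, a connected leafless subgraph $\Theta_j$ with nonabelian fundamental group, and the $\Theta_j$ are disjoint. In particular, no strand is parked inside an edge with both ends on $\Theta$. Each occupied component of $\Gamma-\Theta$ has a vertex of degree at least three, so the strands can be moved onto their graphs $\Theta_j$ simultaneously. The vertex sets of $\Theta$ and of the $\Theta_j$ now define a region, and $F$ lies in a block. Thus $z\le\kappa(\cG)$, a contradiction.
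\end{proof}

\begin{proposition}\label{prop:disjoint}
\begin{enumerate}
\item Let $\cG_1,\cG_2$ be commuting tame groups with $s_{F_1}(\cG_1)s_{F_2}(\cG_2)\ne0$. Then $V(F_1)\cap V(F_2)=\emptyset$. If $G=P$, the two blocks also have different strands.
\item Let $\cG_1,\dots,\cG_n$ be commuting tame groups with $s_{W_i}(\cG_i)=1$. If $G=P$, assume that all blocks $F$ with $s_F(\cG_i)\ne0$ have the same strand $j_i$. Let $R=\prod F_i$ be a region with $V(F_i)=W_i$, where $F_i$ has strand $j_i$ if $G=P$. Then $\cG=\cG_1\cdots\cG_n$ is concentrated on $R$, and $\kappa_{R\cap gRg^{-1}}(\cG)=0$ for $g\notin R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume that $G=P$. Let $T_1$ be the label set of $F_1$. Cut the given projection by some $a_T(\cG_1)$ to get $z\ne0$; then $\emptyset\ne T\subset T_1$. The group $\cG_2z$ is concentrated on $\lk T$ by Lemma \ref{lem:gap}, and on $T_1\cup\lk T_1$ by Lemma \ref{lem:conj}. So it is concentrated on the parabolic subgroups of $F_2$ with labels in $\lk T_1$. If the blocks shared a strand or a vertex, each of these would be cyclic or lie in a smaller block. This contradicts $z\le s_{F_2}(\cG_2)$.

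(2) To prove concentration, apply $\iota$ and cut so that each $\cG_i$ has a single strand. This is harmless, because different assignments of strands give regions that are conjugate in $B_n\Gamma$. Let $T_i$ be the labels of that strand on $\Gamma_{W_i}$. By (1) and Lemma \ref{lem:conj}, $\cG$ is concentrated on $\bigcap(T_i\cup\lk T_i)=\bigcup T_i$. A parabolic subgroup with these labels is conjugate to $R$ or leaves some strand fixed. Those of the second kind contribute nothing, since each $\cG_i$ is nowhere amenable.

Lemma \ref{lem:blocks}(4) now gives $s_{F_i}(\cG_i)=1$. If $g\notin R$, then $g\notin N_G(F_i)$ for some $i$. The same lemma gives $\kappa_{R\cap gRg^{-1}}(\cG_i)\le\kappa_{F_i\cap gF_ig^{-1}}(\cG_i)=0$.
\end{proof}

\section{Superrigidity for Graph Braid Groups}\label{sec:main}

\subsection{Preliminary notation}

To prove both theorems at once, we allow one group to be a braid group in two ways. For Theorem \ref{thm:main} the two will coincide.

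\begin{assumption}\label{ass}
The graph $\Gamma$ is $13n$-rich, and $\Gamma'$ is a graph whose vertex set $V'$ satisfies $|V'|\le|V|$. The group $G$ is identified with both $B_n\Gamma$ and $B_n\Gamma'$, or with both $P_n\Gamma$ and $P_n\Gamma'$. Finally, $M=LG=L\Lambda$.
\end{assumption}

Then $M$ is a factor, so $\Lambda$ is icc and $\Delta(M)$ has trivial relative commutant in $\cM=LG\ovt M$. Blocks of $\Gamma$ are called \emph{source blocks} and denoted by $H$. Blocks of $\Gamma'$ are called \emph{target blocks} and denoted by $F$. We put $r=r(\Gamma)\ge r(\Gamma')$, and write $\Delta H=\{\Delta(u_g):g\in H\}$.

A block commutes with the other $n-1$ factors of a region. By Theorem \ref{thm:delta}(1) and Proposition \ref{prop:locate}, its image under $\Delta$ is tame with respect to either graph. We write $s_F(H)$, $s_W(H)$ and $z_v(H)$ for the projections of $\Delta H$ with respect to $\Gamma'$.

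\subsection{Keeping blocks apart}

\begin{lemma}\label{lem:sigma}
For each target block $F$ there is a subgroup $\Sigma\le\Lambda$ with $LF\prec L\Sigma$ which, as a unitary group in $M$, is tame with respect to $\Gamma$.
\end{lemma}

\begin{proof}
In this proof $\kappa$ and $y$ refer to $\Gamma$, and we suppress $\iota$. Nonamenable subgroups of $\Lambda$ are nowhere amenable in $M$. We first prove a claim.

\smallskip
\emph{Let $\Omega=\bigcup\Omega_k$ be an increasing union of subgroups of $\Lambda$, with $(LH)'\cap M\prec L\Omega$ for some source block $H$. If $\Sigma_k\le\Lambda$ is nonamenable and commutes with $\Omega_k$, then $\tau(\kappa(\Sigma_k))\to1$.}
\smallskip

Taking weak* limits of functionals shows that $y(\Omega_k)$ decreases to $y(\Omega)$. By Proposition \ref{prop:locate}(2), it suffices to show that $y(\Omega)=0$. Otherwise, let $\varphi$ be a corresponding nonzero functional on $\cB_X$. Then $\varphi\circ(\mathrm{id}\otimes\tau)$ is a $\Delta(L\Omega)$-central functional on $\cB_X\ovt M$. Let $(b_l)$ be a nonzero intertwiner from $\cC=U((LH)'\cap M)$ to $L\Omega$. The functional
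$$S\mapsto\sum_l\varphi\bigl((\mathrm{id}\otimes\tau)(\Delta(b_l)^*S\Delta(b_l))\bigr)$$
is $\Delta(\cC)$-central and has the required normality. Its value at $1$ is $\varphi(1)\sum\tau(b_l^*b_l)>0$. So $y(\Delta\cC)\ne0$, contrary to Proposition \ref{prop:locate}(1). This proves the claim.

Since $\Delta F$ is tame, $\Delta(LF)\prec LH\ovt M$ for a source block $H$. Theorem \ref{thm:delta}(2) and the claim give a nonamenable $\Sigma$ with $LF\prec L\Sigma$ and $\kappa(\Sigma)\ne0$. Thus $L\Sigma\prec LH_1$ for a source block $H_1$. Passing to commutants \cite[Lemma 3.5]{Va08}, we get
$$(LH_1)'\cap M\prec(L\Sigma)'\cap M\subset L\Omega,$$
where $\Omega$ is the group of elements of $\Lambda$ with finitely many $\Sigma$-conjugates. Exhaust $\Omega$ by finitely generated subgroups. Each commutes with a finite-index subgroup of $\Sigma$, which has the same $\kappa$ as $\Sigma$. A second use of the claim gives $\kappa(\Sigma)=1$.
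\end{proof}

\begin{lemma}\label{lem:max}
If $|V(H)\cup V(H')|>r$, then $\cE(\Delta H,F)\perp\cE(\Delta H',F)$ for every target block $F$.
\end{lemma}

\begin{proof}
Take $\Sigma$ as in Lemma \ref{lem:sigma}, and work first in $L^2M$. Suppose that $\cE(H,L\Sigma)\,s_{H_1}(\Sigma)\ne0$ for a source block $H_1$. Then $LH\prec LH_1$, so a finite-index subgroup of $H$ is conjugate into $H_1$, and $V(H)\subset V(H_1)$. No $H_1$ can serve both $H$ and $H'$. Since the projections $s_{H_1}(\Sigma)$ sum to $1$, the spaces $\cE(H,L\Sigma)$ and $\cE(H',L\Sigma)$ are orthogonal. Let $e_H,e_{H'}$ be their projections in $\cB=\langle M,e_{L\Sigma}\rangle=\ell^\infty(\Lambda/\Sigma)\rtimes\Lambda$.

The map $\Delta$ extends to a trace-preserving embedding $\cB\to\cB\ovt M$ by $f\mapsto f\otimes1$ on $\ell^\infty(\Lambda/\Sigma)$. Let $\Phi$ be the trace-preserving expectation onto its image. Suppose that a projection $e\in\cB\ovt M$ has finite trace and commutes with $\Delta H$. Then $\Phi(e)=\Delta(b)$, where $b\ge0$ has finite trace and commutes with $H$. So $b=e_Hb$, and $e\le\Delta(e_H)$ because $\Phi$ is faithful. The same holds for $H'$. Therefore
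$$\cE(\Delta H,L\Sigma\ovt M)\perp\cE(\Delta H',L\Sigma\ovt M).$$

Let $(b_l)$ be a nonzero intertwiner from $LF$ to $L\Sigma$. Right multiplication by $b_l\otimes1$ carries $\cE(\Delta H,F)$ into $\cE(\Delta H,L\Sigma\ovt M)$, and likewise for $H'$. Put $b=\sum b_lb_l^*$. Then $\langle\xi(b\otimes1),\eta\rangle=0$ for all $\xi\in\cE(\Delta H,F)$ and $\eta\in\cE(\Delta H',F)$.

The element $b\ne0$ commutes with $LF$, so it lies in $L(N_G(F))$. Indeed, a group element that centralizes a finite-index subgroup of $F$ normalizes $F$, by Lemma \ref{lem:blocks}(1). Both spaces are right modules over the factor $L(N_G(F))$, which has no proper nonzero ideals. So $\xi\perp\eta$.
\end{proof}

We will often \emph{work inside} a source block $H_1$, in the following sense. Fix a target block $F_1$, with $N_G(F_1)=F_1\times Z$. Cut by $s_{F_1}(H_1)$ and apply a conjugator $w_1$, so that $\Delta H_1$ lies in $\cM_{F_1\times Z}$.

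Let $H\le H_1$ and $F\le F_1$ be blocks. The projections $s_{V(F)}(H)$ and $s_F(H)$ now agree. By Lemma \ref{lem:blocks}(3) and the restriction principle, concentration on $F$ can be tested in the group $F_1\times Z$. Since $F$ is malnormal in $F_1$, Lemma \ref{lem:conj} applies in this group with $C=F\times Z$. It gives a \emph{local conjugator} $w\in\cM_{F_1\times Z}$ for $(H,F)$, with
$$ww^*=s_F(H),\qquad w^*(\Delta H)w\subset\cM_{F\times Z}.$$
By the restriction principle, $w$ also carries the hull projections of blocks contained in $H$ into $\cM_{F\times Z}$.

\begin{lemma}\label{lem:sep}
If $H$ is separated from $H'$, then $s_F(H)\cE(\Delta H,F)\perp\cE(\Delta H',F)$ for every target block $F$.
\end{lemma}

\begin{proof}
Choose $H_1\ge H$ with $|V(H_1)\cup V(H')|>r$. For each conjugacy class of blocks with $s_F(H)s_{F_1}(H_1)\ne0$, take a representative $F_1\ge F$, and let $w_1,w$ be as above. The partial isometries $w_1w$ lie in $s_F(H)\cE(\Delta H,F)$, and their left supports sum to $s_F(H)$. By Lemma \ref{lem:conj}, they generate this space as a right $\cM_{N_G(F)}$-module.

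On the other hand, $w_1w\in\cE(\Delta H_1,F_1)$. By Lemma \ref{lem:max}, it is orthogonal to $\cE(\Delta H',F_1)\supset\cE(\Delta H',F)$. The last space is a right $\cM_{N_G(F)}$-module, and the result follows.
\end{proof}

\begin{proposition}\label{prop:compare}
\emph{(Comparison)} Work inside $H_1$. Let $w,w'$ be local conjugators for $(H,F)$ and $(H',F')$.
\begin{enumerate}
\item If $H\cap H'$ contains a block and $F'\le F$, then $w^*w'\in\cM_{F\times Z}$.
\item If $H$ is separated from $H'$ and $F'=F$, then $\Pi_{F\times Z}(w^*w')=0$.
\end{enumerate}
Consequently, let $H,H'$ be source blocks that contain a common block and lie in a common block. If $H$ is separated from $H'$, then $s_W(H)s_W(H')=0$ for all $W$.
\end{proposition}

\begin{proof}
In (1), let $H_0\le H\cap H'$ be a block. Both $w$ and $w'$ lie in the space $\cE(\Delta H_0,F)$ formed in $\cM_{F_1\times Z}$, so Lemma \ref{lem:conj}(1) applies. Statement (2) follows from Lemma \ref{lem:sep}. When both apply, $w^*w'=0$. Summing over $F_1$ gives the last assertion.
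\end{proof}

\subsection{Recovering the vertices}

Fix a good $x$ and a strand $i$, at the vertex $x_i$. We write $A+a$ for $A\cup\{a\}$. Call $A\subset V$ \emph{standard} if $|A|\le14$, the only occupied vertex of $A$ is $x_i$, and $A$ has a \emph{hub}: three vertices other than $x_i$, each adjacent to all other vertices of $A$. Put $H_A=F_A(x)$. Richness always provides a new hub, joined to all the vertices under consideration.

\begin{lemma}\label{lem:size}
If $A$ is standard and $s_W(H_A)\ne0$, then $|W|=|A|$.
\end{lemma}

\begin{proof}
Start from $x_i$ and a hub, add the other vertices of $A$ one at a time, and continue by Lemma \ref{lem:chain}(2). This is a chain of blocks through $H_A$, of sizes $4,5,\dots,r$, each separated from the next. All their hull projections commute. On a nonzero product of these projections, the target vertex sets are nested, and they increase strictly by Proposition \ref{prop:compare}. Their sizes lie between $4$ and $r(\Gamma')\le r$.
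\end{proof}

Thus $\sum_vz_v(H_A)=|A|$, and $s_W(H_A)=\prod_{v\in W}z_v(H_A)$ when $|W|=|A|$.

\begin{proposition}\label{prop:magic}
We have $|V'|=|V|$. For each good $x$ there are projections $p_{a,v}(x)$, $a\in V$, $v\in V'$, with all row and column sums equal to $1$, such that
\begin{equation}\label{eq:linear}
z_v(H_A)=\sum_{a\in A}p_{a,v}(x)
\end{equation}
for every strand and every standard $A$ with $|A|\le8$. The projections $p_{a,v}(x)$ with $a\in A$ and $v\in V'$ commute. Also $p_{a,v}(gx)=\Delta(u_g)p_{a,v}(x)\Delta(u_g)^*$.
\end{proposition}

\begin{proof}
Fix the strand $i$. Suppose that $A+a+b$ is standard, with $x_i$ and a hub in $A$ and with $a,b\notin A$ distinct. Cut by $s_W(H_A)\,s_{W+v+v'}(H_{A+a+b})$. Then $s_{W+v}+s_{W+v'}=1$ for each of $H_{A+a}$ and $H_{A+b}$. By Proposition \ref{prop:compare}, $s_{W+v}(H_{A+a})=s_{W+v'}(H_{A+b})$. Summing over all cuts gives
\begin{equation}\label{eq:square}
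z_v(H_{A+a+b})-z_v(H_{A+b})=z_v(H_{A+a})-z_v(H_A).
\end{equation}

For an unoccupied vertex $a$, define the projection $p_{a,v}=z_v(H_{A+a})-z_v(H_A)$. Here $a\notin A$, and $A+a$ is standard, has at most eight vertices, and has a hub in $A$. To see that $A$ is irrelevant, compare it with a choice $A'$ of size four. Add to $A$ a new hub joined to $A\cup A'\cup\{a\}$, and then the vertices of $A'$. By \eqref{eq:square} nothing changes, and at most $14$ vertices are involved. The same set is reached from $A'$.

Each row $(p_{a,v})_v$ sums to $1$. For $a\ne b$, the projections $p_{a,v}$ and $p_{b,v'}$ are increments along one chain $H_A<H_{A+a}<H_{A+a+b}$. So they commute, and they are orthogonal if $v=v'$.

Next put $p_{x_i,v}=z_v(H_A)-\sum_{a\in A-x_i}p_{a,v}$, for standard $A$ with $|A|\le8$. This is unchanged on shrinking $A$ to $x_i$ and a hub. Any two hubs are both joined to a third, so it is independent of $A$. If $A$ has two disjoint hubs, then $p_{a,v}\le z_v(H_A)$ for all $a\in A-x_i$. Such an $A$ can contain any given unoccupied $a$. Hence $p_{x_i,v}$ is a projection orthogonal to all these $p_{a,v}$. Its row sums to $1$. It commutes with $p_{b,v'}$, as we see by using a set $A$ for which $A+b$ defines $p_{b,v'}$.

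We now have a row for each occupied vertex. For each unoccupied vertex, choose any strand to define its row. Consider two entries of column $v$ defined by different strands. They lie under $z_v(H_A)$ and $z_v(H_{A'})$ for disjoint sets $A,A'$, so they are orthogonal by Proposition \ref{prop:disjoint}(1). Thus every column sum is at most $1$. The total is $|V|\ge|V'|$, so $|V|=|V'|$ and every column sum is $1$. Each row is therefore determined by the others, and does not depend on the strand chosen. Equivariance is clear from the construction.
\end{proof}

When a strand moves from $u$ to $u'$, the rows $u$ and $u'$ might conceivably be exchanged, so that the image of the strand does not move. We now exclude this.

\begin{proposition}\label{prop:fold}
\emph{(No Folding)} If $x'$ is obtained from a good $x$ by a simple move, then $p_{a,v}(x')=p_{a,v}(x)$ for all $a,v$.
\end{proposition}

\begin{proof}
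Let the move go from $u$ to $u'$. The rows $a\ne u,u'$ can be computed with another strand and with sets avoiding $u,u'$, so they do not change. Hence the sum of the rows $u$ and $u'$ does not change. Fix $v$, and put $q=p_{u,v}(x)$ and $q'=p_{u',v}(x')$. It suffices to prove that $qq'=0$. For then $p_{u,v}(x)\le p_{u,v}(x')$ for all $v$, and the row sums force equality.

Choose disjoint unoccupied triangles $B_1,B_2$ such that, with $B=B_1\cup B_2$, the set $B+u+u'$ is an $8$-clique. Put
$$H=F_{B+u}(x),\qquad H'=F_{B+u'}(x'),\qquad H^+=F_{B+u+u'}(x)=F_{B+u+u'}(x').$$
Define $H_j,H_j',H_j^+$ in the same way from $B_j$. As $F^+$ ranges over conjugacy classes of target blocks and $\rho$ over maps $B\to V'$, the projections
$$e=s_{F^+}(H^+)\prod_{b\in B}p_{b,\rho(b)}(x)$$
form a partition of unity commuting with $q$ and $q'$. Fix one with $eq\ne0$. By \eqref{eq:linear}, the set $W=\rho(B)+v$ has seven elements, and $V(F^+)=W+v'$ for some $v'$. Put $W_j=\rho(B_j)+v$. Again by \eqref{eq:linear},
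\begin{gather*}
eq=es_W(H)=es_{W_j}(H_j),\qquad eq'=es_W(H')=es_{W_j}(H_j'),\\
e\le s_{W_j+v'}(H_j^+),
\end{gather*}
and $e$ commutes with all these projections.

Work inside $H^+$, with $F^+=\pi_1(\Gamma'_{W+v'},v)$. Write $F_Y=\pi_1(\Gamma'_Y,v)$ for the admissible sets $Y=W,W_j,W_j+v'$. Let $w,w',w_j,w_j',w_j^+$ be local conjugators for
$$(H,F_W),\quad(H',F_W),\quad(H_j,F_{W_j}),\quad(H_j',F_{W_j}),\quad(H_j^+,F_{W_j+v'}).$$
The projections $p_{b,\rho(b)}(x)$ are built from hull projections of blocks contained in $H$, so $w^*ew\in\cM_{F_W\times Z}$. Put $c=w^*ew'=(w^*ew)w^*w'$. Proposition \ref{prop:compare}(2) gives $\Pi_{F_W\times Z}(c)=0$.

On the other hand, the identities above show that
$$c=(w^*ew)(w^*w_j)(w_j^*w_j^+)\bigl((w_j^+)^*w_j'\bigr)\bigl((w_j')^*w'\bigr),\qquad j=1,2.$$
By Proposition \ref{prop:compare}(1), the Fourier support of $c$ lies in $\pi_1(\Gamma'_W\cup\Gamma'_{W_j+v'},v)\times Z$ for both $j$. The two subgraphs meet in $\Gamma'_W$, together with either the vertex $v'$ or the pendant edge $vv'$. So $c\in\cM_{F_W\times Z}$. Hence $c=0$, and $eqq'=wc(w')^*=0$.
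\end{proof}

By Lemma \ref{lem:moves}, $p_{a,v}(x)$ does not depend on $x$. It therefore commutes with $\Delta(M)$, and is a scalar. So there is a bijection $\sigma:V\to V'$ such that
\begin{equation}\label{eq:sigma}
s_{\sigma(A)}(H_A)=1\qquad\text{for all standard $A$ with $|A|\le8$.}
\end{equation}

If $G$ is pure, we also follow the strands. For a target strand $j$, the sum of the $s_F(H)$ over the classes of blocks $F$ with strand $j$ is the same for any two nested source blocks. The standard blocks of strand $i$, at all good $0$-cells, are connected by inclusions. So this sum is also invariant under $\Delta G$, and is a scalar. Thus each source strand has a definite target strand. By Proposition \ref{prop:disjoint}(1), this correspondence is a permutation.

\subsection{Recovering the group}

Let $x$ be good. A \emph{partner} of $x$ is a good $0$-cell $y$ for $\Gamma'$ whose occupied vertices are the images of those of $x$ under $\sigma$. If $G$ is pure, the strands must correspond as above. The partners of $x$ form one $G$-orbit.

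Let $R=\prod F_{A_i}(x)$ be a region in which each $A_i$ is a clique with at most eight vertices, and put $R^y=\prod F_{\sigma(A_i)}(y)$. By \eqref{eq:sigma}, Proposition \ref{prop:disjoint}(2) and Lemma \ref{lem:conj}, there is a unitary $w_R$ with
$$\cE(R,y):=\cE(\Delta R,R^y)=w_RL^2\cM_{R^y}.$$
If $R\le S$ are two such regions, then
\begin{equation}\label{eq:nest}
w_S^*w_R\in\cM_{S^y},\qquad\text{and so}\qquad\cE(R,y)\subset\cE(S,y)=w_RL^2\cM_{S^y}.
\end{equation}
Indeed, Lemma \ref{lem:blocks}(3) lets us apply Lemma \ref{lem:conj} to $w_S^*(\Delta R)w_S$ in the group $S^y$. This gives a unitary $w\in\cM_{S^y}$ with $w_Sw\in\cE(R,y)$.

These spaces are right $M$-submodules of $\ell^2G\otimes L^2M$. Their projections lie in $B(\ell^2G)\ovt M$, whose trace $\Tr$ measures dimension over $M$. We need one computation. Let $S,S'\le G$ and $h\in G$ satisfy $S\cap h^{-1}S'h=1$. Let $w,w'$ be unitaries, and let $e,e'$ be the projections onto $wL^2\cM_S$ and $w'(L^2\cM_{S'})(u_h\otimes1)$. The $(g,g')$ matrix entry of $w^*w'$ is its Fourier coefficient at $gg'^{-1}$. Therefore
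\begin{equation}\label{eq:trace}
\Tr(e\wedge e')\le\Tr(ee'e)=\|\Pi_{Sh^{-1}S'}(w^*w')\|_2^2\le1.
\end{equation}

A \emph{frame} at $x$ is a family $A=(A_i)$ of disjoint unoccupied triangles, with $A_i$ joined to $x_i$. It defines the region $R_A=\prod F_{A_i+x_i}(x)$. Frames $A,B$ are \emph{compatible} if they are disjoint and each $A_i\cup B_i$ is a clique. By richness, for any three frames there is a fourth compatible with each of them.

\begin{proposition}\label{prop:line}
For compatible frames $A,B$, the module
$$\cK(x,y)=\cE(R_A,y)\cap\cE(R_B,y)$$
has dimension $1$ over $M$, and does not depend on $A$ and $B$.
\end{proposition}

\begin{proof}
Take a frame $C$ compatible with both. Put $R_{AB}=\prod F_{A_i\cup B_i+x_i}(x)$, and define $R_{AC},R_{BC}$ likewise. Write $S_A=R_A^y$ and $w_A=w_{R_A}$, let $e_A$ be the projection onto $\cE(R_A,y)$, and use the same notation for the other regions.

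In the $i$th factor, the graphs on $\sigma(A_i+x_i)$, $\sigma(B_i+x_i)$ and $\sigma(C_i+x_i)$ are connected and meet only at $\sigma(x_i)$. A union of spanning trees for them gives a free basis, and the $i$th factor of each of our six groups is generated by a subset of it. Hence $S_A\cap S_B=1$, $S_{AB}\cap S_{AC}=S_A$, and so on. Retracting onto $S_{AB}$ shows that
$$S_{AB}\cap S_{AC}S_{BC}=S_AS_B.$$

By \eqref{eq:nest}, $w_A$ is a conjugator for both $R_{AB}$ and $R_{AC}$. So $e_{AB}$ and $e_{AC}$ commute, with product $e_A$. The same holds for the other two pairs. Therefore $e_A,e_B,e_C$ commute, and
\begin{equation}\label{eq:three}
e_Ae_B=e_{AB}e_{AC}e_{BC}=e_Ae_C.
\end{equation}
Again by \eqref{eq:nest}, the unitary $w_A^*w_B=(w_A^*w_C)(w_C^*w_B)$ has Fourier support in $S_{AB}\cap S_{AC}S_{BC}=S_AS_B$. So \eqref{eq:trace} gives $\Tr(e_Ae_B)=1$.

If $B,B'$ are both compatible with $A$, choose $C$ compatible with all three. Then \eqref{eq:three} gives $e_Ae_B=e_Ae_{B'}$. Since any two frames are compatible with a common frame, independence follows.
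\end{proof}

Directly from the definitions, for $g,h\in G$,
\begin{equation}\label{eq:equiv}
\cK(gx,hy)=\Delta(u_g)\,\cK(x,y)\,(u_h^*\otimes1).
\end{equation}

\begin{proposition}\label{prop:edge}
Let $x'$ be obtained from $x$ by a simple move from $u$ to $u'$, and let $y$ be a partner of $x$. Then $\sigma(u)$ and $\sigma(u')$ are adjacent, and $\cK(x',y')=\cK(x,y)$ for some partner $y'$ of $x'$.
\end{proposition}

\begin{proof}
Choose compatible $A,B$ that are frames at both $x$ and $x'$. Enlarge $R_A$ and $R_B$ by adding $u'$ to the vertex set of the moving strand. The resulting groups $R_A^+,R_B^+$ are regions at both $x$ and $x'$. Put $S=(R_A^+)^y$, $S'=(R_B^+)^y$, $\cE=\cE(R_A^+,y)$ and $\cE'=\cE(R_B^+,y)$. The only edge that the graphs of $S$ and $S'$ can share joins $\sigma(u)$ to $\sigma(u')$. So $S$ meets every conjugate of $S'$ trivially. By \eqref{eq:nest} and \eqref{eq:trace},
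$$\cK(x,y)=\cE\cap\cE',$$
and $c=w_{R_A^+}^*w_{R_B^+}$ has Fourier support in $SS'$.

Starting at $y$, move the strand at $\sigma(u)$ to $\sigma(u')$ within the graph of $S$, and separately within the graph of $S'$. This gives partners $y_1$ and $y_2=hy_1$ of $x'$, with $\cK(x',y_1)\subset\cE$ and $\cK(x',y_2)\subset\cE'$. By \eqref{eq:equiv},
$$\cK(x',y_1)\subset\cE\cap\cE'(u_h\otimes1).$$
Now \eqref{eq:trace} shows that $c$ also has Fourier support in $Sh^{-1}S'$. Hence $h^{-1}=ss'$ with $s\in S$ and $s'\in S'$.

Put $y'=s^{-1}y_1=s'y_2$. It can be reached from $y$ using only labels of $S$, and also using only labels of $S'$. A geodesic from $y$ to $y'$ therefore uses only common labels, so $\sigma(u)$ and $\sigma(u')$ are adjacent. Finally $\cK(x',y')\subset\cE\cap\cE'=\cK(x,y)$, and both modules have dimension $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Gamma'=\Gamma$ in Assumption \ref{ass}. Fix a good $x$ and a partner $y$, and put $\cK=\cK(x,y)$. Let $g\in G$. Join $gx$ to $x$ by simple moves. Proposition \ref{prop:edge} and \eqref{eq:equiv} give $g'\in G$ with
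$$\Delta(u_g)\cK=\cK(u_{g'}\otimes1).$$
As a right $M$-module, $\cK$ is isomorphic to $L^2M$. Let $\zeta\in\cK$ correspond to $1$. The map $\xi\mapsto\Delta(u_g)\xi(u_{g'}^*\otimes1)$ is an $M$-linear unitary of $\cK$. Hence
$$\Delta(u_g)\zeta=\zeta(u_{g'}\otimes b)$$
for a unitary $b\in M$.

Fix a finite sum $\zeta_0=\sum\mu_{s,t}v_s\otimes v_t$ with $\|\zeta-\zeta_0\|_2<1/10$. Then
$$|\langle\Delta(u_g)\zeta_0,\zeta_0(u_{g'}\otimes b)\rangle|\ge\tfrac12.$$
Write $u_g=\sum_{h\in\Lambda}\lambda_hv_h$. The inner product is a linear combination, with coefficients $\mu_{s,t}\overline{\mu_{s',t'}}$, of the sums
$$\sum_h\lambda_h\,\langle v_{hs},v_{s'}u_{g'}\rangle\,\langle v_{ht},v_{t'}b\rangle.$$
By the Cauchy--Schwarz inequality, each has modulus at most $\max_h|\lambda_h|$. So
$$\max_h|\lambda_h|\ge\tfrac12\Bigl(\sum|\mu_{s,t}|\Bigr)^{-2},$$
a bound independent of $g$. Theorem \ref{thm:delta}(3) completes the proof.
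\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
If the algebras are isomorphic, so are the groups, by Theorem \ref{thm:main}. The group $B_n\Gamma$ or $P_n\Gamma$ has cohomological dimension $n$, since it acts freely on $\widetilde D$ and contains $\mathbb{Z}^n$. So $n=n'$. By symmetry we may assume that $|V'|\le|V|$, and then Assumption \ref{ass} holds. Every edge of $\Gamma$ is crossed by a simple move from some good $0$-cell. By Proposition \ref{prop:edge}, the bijection $\sigma$ sends edges to edges. Since $|V'|=|V|$, we may also exchange the two graphs. So they have equally many edges, and $\sigma$ is an isomorphism. The converse is clear.
\end{proof}

\section{A Class of Examples}\label{sec:ex}

Fix $n\ge2$ and put $k=13n$.

\begin{example}
The complete graph $K_m$ is $k$-rich for $m\ge2k+2$. For instance, $B_2K_m$ is W*-superrigid for $m\ge54$. This group is a subgroup of a right-angled Artin group, and the fundamental group of a compact nonpositively curved square complex. A finite presentation can be read off from \cite{FS}.

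More generally, the join of any graph with $K_{2k+2}$ is $k$-rich. Inclusions of graphs induce injections of braid groups \cite{Ab}. So every $n$-strand graph braid group embeds in a W*-superrigid one.
\end{example}

\begin{example}
Choose a graph uniformly at random on $m$ labeled vertices, and fix a division of the vertices into two halves. The probability that some $k$ vertices lack a common neighbor in one of the halves is at most
$$2\binom mk(1-2^{-k})^{\lfloor m/2\rfloor-k},$$
which tends to $0$. So Theorems \ref{thm:main} and \ref{thm:graph} apply to almost all graphs.
\end{example}

\begin{corollary}
Let $G$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item $LG$ is not the von Neumann algebra of any right-angled Artin group.
\item If $C_r^*G\cong C_r^*\Lambda$ for a countable group $\Lambda$, then $G\cong\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Example \ref{ex:theta}, the algebra of a nontrivial right-angled Artin group is shared by groups with different abelianizations. This proves (1).

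Any two elements of $\bA$ commute or generate a nonabelian free group \cite{Ba}. So an amenable normal subgroup of $P$ is central, hence trivial. Since $G$ is torsion-free, it also has no nontrivial amenable normal subgroup. By \cite{BKKO}, $C_r^*G$ has a unique trace. An isomorphism as in (2) therefore extends to the von Neumann algebras.
\end{proof}

\begin{note}
Some hypotheses are needed. The group $B_1\Gamma$ is always free, and $B_2\Gamma$ is free when one vertex lies on every cycle \cite{FS}. The constant $13n$ has not been optimized. Sparse graphs are not covered: Section \ref{sec:locate} applies to them, but Section \ref{sec:main} needs the chains and cliques that richness provides.
\end{note}

\end{document}
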